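# Dirichlet heat kernels of stable-like jump processes in arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided estimates for the heat kernel of a symmetric stable-like jump process that is killed on leaving an arbitrary open set and by an arbitrary locally bounded potential κ ≥ 0. The estimates hold for all times, with constants independent of the set and the potential. They apply to $\Delta^{\alpha/2}$, to $\Delta^{\alpha/2}+a^\beta\Delta^{\beta/2}$ uniformly in $a\ge0$, and to operators with measurable coefficients on doubling metric measure spaces. For operators of order less than 2 we identify the exact exponential factor, with polynomial corrections that are optimal for $\Delta^{\alpha/2}$. As consequences, we characterize the sets on which the Varopoulos-type factorization holds, prove a backward boundary Harnack inequality in every open set, and find the exact time at which intrinsic ultracontractivity begins.

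## 1. Introduction

### 1.1 Previous results

Chen, Kim and Song obtained sharp estimates of the Dirichlet heat kernel $p_D$ in $C^{1,1}$ open sets for $\Delta^{\alpha/2}$ [1] and for $\Delta^{\alpha/2}+a^\beta\Delta^{\beta/2}$ [2]. Their estimates hold on bounded time intervals, and for all times if $D$ is bounded. Following Varopoulos's work on diffusions [3], Bogdan, Grzywny and Ryznar [4] proved for $\Delta^{\alpha/2}$ the factorization

$$p_D(t,x,y)\asymp \mathbb P_x(\tau_D>t)\,\mathbb P_y(\tau_D>t)\,p(t,x,y).\tag{1}$$

Here $p$ is the free kernel and $D$ is *fat*: at the relevant scales $r$, each set $D\cap B(x,r)$ with $x\in D$ contains a ball of radius comparable to $r$. This was extended to other Lévy processes [5], and to jump processes with critical killing on metric measure spaces [6], again in fat sets.

Formula (1) fails in general. Outside its range, two-sided estimates are known for special families, notably horn-shaped regions [7] and confining potentials comparable to a radial profile [8, 9]. Those estimates contain integral terms that are precursors of ours.

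For arbitrary open sets, the known results include the elliptic boundary Harnack principle [10, 11] and, for stable processes, ground state estimates and criteria for intrinsic ultracontractivity [12]. The exact exponential decay rate of the survival probability was found only recently [13], improving [14]. To my knowledge, no matching upper and lower bounds for $p_D$ were known in arbitrary open sets, even for $\Delta^{\alpha/2}$. This paper proves such bounds.

### 1.2 Setting

Let $(M,d)$ be a metric space with compact closed balls, and let $\mu$ be a Radon measure with full support. Write $dz$ for $\mu(dz)$ and $V(x,r)=\mu(B(x,r))$. Let $\phi$ be an increasing homeomorphism of $[0,\infty)$, and put $r_t=\phi^{-1}(t)$. We assume the following.

**(A1)** There are $\nu>0$ and $0<\beta_1\le\beta_2$ such that, for $0<r\le R$,
$$\frac{V(x,R)}{V(x,r)}\le C\Big(\frac Rr\Big)^{\nu},\qquad c\Big(\frac Rr\Big)^{\beta_1}\le\frac{\phi(R)}{\phi(r)}\le C\Big(\frac Rr\Big)^{\beta_2}.$$

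**(A2)** $X$ is a conservative $\mu$-symmetric Hunt process with regular Dirichlet form
$$\mathcal E(f,f)=\frac12\iint (f(x)-f(y))^2J(x,y)\,dx\,dy,\qquad J(x,y)=J(y,x)\asymp\frac1{V(x,d(x,y))\,\phi(d(x,y))}.$$

**(A3)** $X$ has a continuous transition density satisfying
$$p(t,x,y)\asymp\frac1{V(x,r_t)}\wedge\frac t{V(x,d(x,y))\,\phi(d(x,y))}.$$

This is the standard class of mixed stable-like processes [15, 16]. On $\mathbb R^n$ with $\beta_2<2$, every measurable kernel $J$ as in (A2) gives such a process. The operator $\Delta^{\alpha/2}+a^\beta\Delta^{\beta/2}$ corresponds to $\phi(r)=(r^{-\alpha}+a^\beta r^{-\beta})^{-1}$, and by scaling its constants do not depend on $a\ge0$.

Put $\gamma=\nu/\beta_1$. Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ depend only on the constants in (A1)–(A3).

Let $D\subset M$ be **any** nonempty open set and $\kappa:D\to[0,\infty)$ **any** Borel function that is locally bounded in $D$. Kill $X$ at rate $\kappa$, and also at $\tau_D=\inf\{s\ge0:X_s\notin D\}$. Let $\zeta$ be the lifetime, $P^D_t=e^{-tH}$ the killed semigroup on $L^2(D)$, and $p_D$ its kernel. The Dirichlet heat kernel is the case $\kappa=0$. The quadratic form of $H$ is
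$$\mathfrak h(f)=\mathcal E(f,f)+\int_D\kappa f^2,$$
on functions vanishing quasi-everywhere off $D$.

Two elliptic quantities enter the estimates. The first is the *torsion function*
$$q_t(x)=1-\mathbb E_xe^{-\zeta/t}=(1+tH)^{-1}1(x).$$
The second is the *local principal eigenvalue*
$$\lambda(z,r)=\inf\{\mathfrak h(f):\ \|f\|_2=1,\ f=0\text{ q.e. off }D\cap B(z,r)\},\qquad \Lambda_t(z)=t\,\lambda(z,r_t).$$
If the ball misses $D$, then $\lambda(z,r)=\infty$ and the integrands involving it below are read as $0$.

### 1.3 Results

**Theorem 1.** *There are $c,C>0$, independent of $D$ and $\kappa$, such that for all $t>0$ and $x,y\in D$,*
$$c\int_D p(t,x,z)\,e^{-C/q_t(z)}\,p(t,z,y)\,dz\ \le\ \frac{p_D(t,x,y)}{q_t(x)\,q_t(y)}\ \le\ C\int_D p(t,x,z)\,e^{-c/q_t(z)}\,p(t,z,y)\,dz .$$

So the heat kernel is controlled by the solution of one elliptic equation, $q+tHq=1$. The theorem does not compute $q_t$, which already in cones is not a function of the distance to the boundary.

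As in Gaussian bounds, the constants in the two exponents differ. When $\beta_2<2$, the next theorem removes this loss.

**Theorem 2.** *There are $c,C>0$ and $\theta\in(0,1]$, independent of $D$ and $\kappa$, such that for all $t>0$ and $x,y\in D$,*
$$p_D(t,x,y)\ge c\,q_t(x)q_t(y)\int_M p(t,x,z)\,(1+\Lambda_t(z))^{-\gamma}e^{-\Lambda_t(z)}\,p(t,z,y)\,dz,\tag{2}$$
$$p_D(t,x,y)\le C\,q_t(x)q_t(y)\int_M p(t,x,z)\,(1+\Lambda_t(z))^{\gamma+2}e^{-\theta\Lambda_t(z)}\,p(t,z,y)\,dz.\tag{3}$$
*If $\beta_2<2$, then (3) holds with $\theta=1$. For $\Delta^{\alpha/2}$ on $\mathbb R^n$, where $\gamma=n/\alpha$, neither of the powers $-\gamma$ and $\gamma+2$ can be improved, even if $\kappa=0$.*

The first consequence settles when (1) holds.

**Corollary 3.** *Let $t_0\in(0,\infty]$. The following are equivalent. In each statement the constants may depend on $D$ and $\kappa$.*

1. *$p_D(t,x,y)\asymp\mathbb P_x(\zeta>t)\,\mathbb P_y(\zeta>t)\,p(t,x,y)$ for $t<t_0$ and $x,y\in D$.*
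2. *The upper bound in statement 1 holds.*
3. *There is $A$ such that $\lambda(x,r)\le A/\phi(r)$ whenever $x\in D$ and $\phi(r)<t_0$.*

**Corollary 4 (backward boundary Harnack inequality).** *Let $\beta_2<2$ and $\varepsilon\in(0,1)$. There is $C_\varepsilon$, independent of $D$ and $\kappa$, such that for $t>0$ and $x,x',y\in D$ with $d(x,x')\le r_t$,*
$$\frac{p_D(t,x,y)}{q_t(x)}\le C_\varepsilon\,\frac{p_D((1-\varepsilon)t,x',y)}{q_t(x')}.$$

**Corollary 5.** *Let $M=\mathbb R^n$ with Lebesgue measure and $\beta_2<2$. Suppose $H$ has compact resolvent and ground state $\varphi_1$. Put*
$$j(x)=\frac1{(1+|x|)^n\phi(1+|x|)},\qquad t_*=\limsup_{|z|\to\infty}\frac{2\log(1/j(z))}{\lambda(z,1)}\in[0,\infty].$$
*Then $\varphi_1\asymp q_1j$, with constants that may depend on $\phi$, $D$ and $\kappa$. The ratio $p_D(t,x,y)/(\varphi_1(x)\varphi_1(y))$ is bounded on $D\times D$ if $t>t_*$, and unbounded if $t<t_*$. In particular, the semigroup is intrinsically ultracontractive if and only if $\lambda(z,1)/\log|z|\to\infty$.*

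The ground state estimate is due to Kwaśnicki [12] for $\Delta^{\alpha/2}$ with $\kappa=0$. For ground states and asymptotic intrinsic ultracontractivity with confining potentials, see Kaleta and Lőrinczi [17].

### 1.4 Method

The formulas describe a path that jumps from near $x$ to a place $z$ where survival is cheap, waits there, and then jumps towards $y$. The lower bound comes from the two-jump term of a perturbation series.

For the upper bound we treat the local eigenvalue as a potential. We show that creating mass at this rate still leaves a semigroup with the off-diagonal decay of the free kernel. We then undo the creation by applying Jensen's inequality along each path, on a time window adapted to that path. Neither argument uses an interior reference point, which is where earlier proofs needed fatness.

## 2. Preliminaries

**Normalization.** Replace $d$ by $d/r_t$, $X_s$ by $X_{ts}$, $\phi$ by $\phi(r_t\,\cdot)/t$, and $\kappa$ by $t\kappa$. This preserves (A1)–(A3) with the same constants, and turns $p_D(t,\cdot,\cdot),q_t,\Lambda_t$ into $p_D(1,\cdot,\cdot),q_1,\Lambda_1$. So in Sections 2–5 we assume $t=1$ and $\phi(1)=1$, and write
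$$q=q_1,\qquad \Lambda=\Lambda_1,\qquad w(x,y)=w_y(x)=p(1,x,y).$$
The free semigroup is denoted by $P_s$.

**The free process.** The following facts are immediate from (A1)–(A3) and will be used throughout.

- $w(x',y)\asymp w(x,y)$ if $d(x,x')\le4$, and $w(x,y)\asymp1/V(x,1)$ if $d(x,y)\le4$.
- $p(s,\cdot,\cdot)\asymp w$ for $s\in[\frac12,3]$, and $p(s,\cdot,\cdot)\le Cs^{-\gamma}w$ for $s\le1$.
- $p(s,x,y)\le CsJ(x,y)$, and $J(x,y)\le Cw(x,y)$ if $d(x,y)\ge1$.

We also have
$$\int_{B(x,R)^c}J(x,y)\,dy\le\frac C{\phi(R)},\qquad \mathbb P_x(\tau_{B(x,R)}\le s)\le\frac{Cs}{\phi(R)},\tag{4}$$
$$\int(1\wedge d(x,y)^2)J(x,y)\,dy\le C\quad\text{if }\beta_2<2.\tag{5}$$
The two integral bounds follow by summing over dyadic annuli. The probability in (4) is at most $2\sup_{z,\,u\le s}\mathbb P_z(d(X_u,z)\ge R/2)$ by the strong Markov property, which gives the stated bound.

If $\sigma$ is the exit time from a ball centred at $x$, and $f(s,z)\ge0$ vanishes for $z$ within some positive distance of that ball, then the Lévy system formula gives
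$$\mathbb E_x[f(\sigma,X_\sigma);\sigma<\zeta]\le\mathbb E_x\int_0^{\sigma\wedge\zeta}\!\!\int J(X_s,z)f(s,z)\,dz\,ds.\tag{6}$$
A positive continuous adapted weight may be inserted on both sides.

**Regularity.** The semigroup $P_s$ is strong Feller, and $\mathbb P_x(\zeta\le s)\to0$ as $s\to0$, locally uniformly in $D$. By the usual argument, $p_D(s,\cdot,\cdot)$ is continuous on $D\times D$, and $q_s$ is continuous and positive on $D$. It therefore suffices to prove the kernel estimates almost everywhere. The function $\lambda(\cdot,r)$ is upper semicontinuous, because compactly supported functions form a core.

Since $p(s,\cdot,\cdot)\le CsJ$, the domain of $\mathcal E$ consists of all $f\in L^2$ for which the double integral in (A2) is finite. Hence, if $\beta_2<2$, multiplication by a bounded Lipschitz function preserves the domain of $\mathfrak h$, by (5).

Finally, the definition of $q_s$ gives
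$$\mathbb P_x(\zeta>\tfrac12)+\int_0^1\mathbb P_x(\zeta>s)\,ds\le Cq(x),\qquad q\le q_s\le q/s\quad(s\le1).\tag{7}$$

### 2.1 The boundary factor

The first lemma is a version of the exit estimate behind the uniform boundary Harnack principle [10, 11]. We give a short proof, in the spirit of the box method used in [11], that allows a potential.

**Lemma 6.** *Let $x_0\in D$ and $\tau=\tau_{B(x_0,1)}$. Then*
$$\mathbb P_{x_0}(\tau\le1,\ \tau<\zeta)\le Cq(x_0),\qquad q(x_0)\le C\,\mathbb E_{x_0}[\tau\wedge\zeta\wedge\tfrac12].$$

*Proof.* Let $\xi$ be the minimum of $\zeta$ and an independent exponential time of mean 1. Then $\xi$ is the lifetime for the potential $\kappa+1$, and $q(x)=\mathbb E_x\xi$. For a large constant $A$, put
$$g(x)=\mathbb P_x(\tau<\xi)-A\,\mathbb E_x[\tau\wedge\xi].$$
Let $B_0=M$ and $B_k=B(x_0,\frac12+2^{-k})$ for $k\ge1$. Let $b=2^{-\beta_2-1}$ and $a_k=b^{k-1}$. We claim that $g\le a_k$ on $B_k$ for all $k\ge0$.

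This is clear for $k=0,1$. Suppose it holds up to some $k\ge1$. Then
$$g\le a_k+\sum_{i=1}^ka_{i-1}1_{M\setminus B_i}\quad\text{on }M.$$
Let $x\in B_{k+1}$ and $\sigma=\tau_{B(x,2^{-k-2})}$, so that $\sigma\le\tau$. For $1\le i\le k$, the ball $B(x,2^{-k-2})$ is at distance at least $2^{-i-2}$ from $M\setminus B_i$. By (4) and (6),
$$\mathbb P_x(X_\sigma\notin B_i,\ \sigma<\xi)\le C2^{i\beta_2}\,\mathbb E_x[\sigma\wedge\xi].$$
Since $\sum_ia_{i-1}2^{i\beta_2}<\infty$, the strong Markov property gives, for $A$ large,
$$g(x)=\mathbb E_x[g(X_\sigma);\sigma<\xi]-A\,\mathbb E_x[\sigma\wedge\xi]\le a_k\mathbb P_x(\sigma<\xi)-\tfrac A2\,\mathbb E_x[\sigma\wedge\xi].$$
For every $s>0$ we have $\mathbb P_x(\sigma<\xi)\le\mathbb P_x(\sigma\le s)+s^{-1}\mathbb E_x[\sigma\wedge\xi]$. Take $s=2a_k/A$ and use (4) to get
$$g(x)\le CA^{-1}2^{k\beta_2}a_k^2.$$
The sequence $2^{k\beta_2}a_k$ is bounded. So the right side is at most $a_{k+1}$ once $A$ is large, independently of $k$. This proves the claim.

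Letting $k\to\infty$ gives $g(x_0)\le0$, that is,
$$\mathbb E_{x_0}[e^{-\tau};\tau<\zeta]=\mathbb P_{x_0}(\tau<\xi)\le A\,\mathbb E_{x_0}[\tau\wedge\xi]\le Aq(x_0).$$
This proves the first assertion. For the second, since $q\le1$,
$$q(x_0)\le\mathbb E_{x_0}[\tau\wedge\xi]+\mathbb P_{x_0}(\tau<\xi)\le(1+A)\,\mathbb E_{x_0}[1-e^{-(\tau\wedge\zeta)}],$$
and $1-e^{-u}\le2(u\wedge\frac12)$. ∎

The next proof uses the splitting of exit positions from [2, 4].

**Lemma 7.** *$p_D(s,x,y)\le Cq_s(x)\,p(s,x,y)$ for all $s>0$ and $x,y\in D$.*

*Proof.* By normalization we may take $s=1$. If $d(x,y)\le4$, then by (7),
$$p_D(1,x,y)\le\mathbb P_x(\zeta>\tfrac12)\sup_zp(\tfrac12,z,y)\le Cq(x)w(x,y).$$

Now fix $R\ge1$, and put $\sigma=\tau_{B(x,R)}$ and $m=1/(V(x,R)\phi(R))$. For almost every $y$ with $4R\le d(x,y)\le8R$,
$$p_D(1,x,y)\le\mathbb E_x[p(1-\sigma,X_\sigma,y);\ \sigma<1\wedge\zeta].$$
On $\{X_\sigma\in B(x,2R)\}$ the integrand is at most $Cm$. By Lemma 6, this event contributes at most $Cmq(x)$. By (6) and (7), its complement contributes at most
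$$Cm\int_0^1\mathbb P_x(\zeta>u)\int p(1-u,z,y)\,dz\,du\le Cmq(x).$$
Since $m\asymp w(x,y)$, the lemma follows. ∎

### 2.2 Torsion function and local eigenvalues

**Lemma 8.**

*(a) There is $c_*\in(0,1]$ such that $\mathbb P_x(\zeta\wedge\tau_{B(z,r)}>s)\le2e^{-c_*\lambda(z,r)s}$ for all $x,z\in M$ and $r,s>0$.*

*(b) $q(z)\le C/(1+\Lambda(z))$ for $z\in D$.*

*(c) Suppose $\Lambda(z)<\infty$. Let $\varphi\ge0$ be a principal eigenfunction on $D\cap B(z,1)$ with $\|\varphi\|_\infty=1$, and let $Z=\{\varphi>1/(2e)\}$. Then*
$$\mu(Z)\ge c(1+\Lambda(z))^{-\gamma}V(z,1),\qquad q\ge\frac1{2e(1+\Lambda(z))}\quad\text{a.e. on }Z.$$

*Proof.* (a) This is standard; compare [14]. Write $\lambda=\lambda(z,r)$, and assume $0<\lambda<\infty$, the other cases being trivial. Split according to whether $X_s\in B(x,Ar_s)$, where $A\ge1$. By (4) and Cauchy–Schwarz, the probability is at most
$$CA^{-\beta_1}+\|p(\tfrac s2,x,\cdot)\|_2\,e^{-\lambda s/2}\,V(x,Ar_s)^{1/2}\le CA^{-\beta_1}+CA^{\nu/2}e^{-\lambda s/2}.$$
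Choose $A$, and then $s=C'/\lambda$, so that this is at most $\frac12$ for every $x$. Then iterate with the Markov property.

(b) Combine $q\le1$, the second assertion of Lemma 6, and (a).

(c) The killed semigroup on $D\cap B(z,1)$ has a bounded nonnegative kernel on a set of finite measure, so $\varphi$ exists. Write $\Lambda=\Lambda(z)$ and $s=1/(1+\Lambda)$. On $B(z,1)$,
$$\varphi\le eP_s\varphi\le\tfrac12+Cs^{-\gamma}\mu(Z)/V(z,1).$$
Taking the supremum gives the bound on $\mu(Z)$. Also $\mathbb P_x(\zeta>u)\ge e^{-\Lambda u}\varphi(x)$. Integrating against $e^{-u}du$ gives $q\ge\varphi/(1+\Lambda)$. ∎

## 3. Proof of the lower bound (2)

Put $F_-(a)=(1+a)^{-\gamma}e^{-a}$. Choose $c_0\in(0,1]$ with $c_0w\le J$. Let $K$ be the operator on $L^2(D)$ with kernel $c_0w$, so that $\|K\|\le c_0$. The quadratic form of $H+K$ is
$$\frac12\iint(f(x)-f(y))^2\,(J-c_0w)(x,y)\,dx\,dy+\int_D(\kappa+c_0)f^2 .$$
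By the Beurling–Deny criterion, $S_s=e^{-s(H+K)}$ preserves positivity. Duhamel's formula reads
$$P^D_s=S_s+\int_0^sS_aKP^D_{s-a}\,da.\tag{8}$$
Thus $0\le S_s\le P^D_s$, and $S_s$ has a nonnegative kernel. Iterating (8) and dropping nonnegative terms, we obtain for $0\le f,g\in L^2(D)$
$$\langle f,P_1^Dg\rangle\ge\int_0^{1/2}\!\!\int_0^{1/2}\langle KS_af,\ S_{1-a-b}\,KS_bg\rangle\,da\,db.\tag{9}$$

**Step 1: the middle of the path.** Let $0<u\le1$ and $\Lambda(z)<\infty$. Put $D_z=D\cap B(z,1)$ and take $\varphi$ from Lemma 8(c). Jensen's inequality for the spectral measure of $H+K$ gives
$$\langle1_{D_z},S_u1_{D_z}\rangle\ge\langle\varphi,S_u\varphi\rangle\ge\|\varphi\|_2^2\,e^{-u(\Lambda(z)+c_0)}\ge cV(z,1)F_-(\Lambda(z)).$$
We have $Kf\ge c\langle f,w_z\rangle$ on $D_z$, and $\int_{B(x,1)}V(z,1)^{-1}dz\le C$. Therefore, for $x,y\in D$,
$$Kf(x)\,Kg(y)\ge c\int\langle f,w_z\rangle\langle g,w_z\rangle\,1_{D_z}(x)1_{D_z}(y)\,\frac{dz}{V(z,1)} .$$
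Integrating against the kernel of $S_u$ yields
$$\langle Kf,S_uKg\rangle\ge c\int\langle f,w_z\rangle\,F_-(\Lambda(z))\,\langle g,w_z\rangle\,dz.\tag{10}$$

**Step 2: the two ends.** For $u\le1$ we have $KP_u^Dw_z\le p(2+u,\cdot,z)\le Cw_z$. So (8) gives
$$\int_0^{1/2}P_s^Dw_z\,ds\le C\int_0^{1/2}S_aw_z\,da.$$
On the other hand, $w_z\ge c\,w(x,z)$ on $B(x,1)$. By Lemma 6,
$$\int_0^{1/2}P_s^Dw_z(x)\,ds\ge c\,w(x,z)\,\mathbb E_x[\tau_{B(x,1)}\wedge\zeta\wedge\tfrac12]\ge c\,q(x)w(x,z).$$
Hence $\int_0^{1/2}\langle S_af,w_z\rangle\,da\ge c\langle f,qw_z\rangle$.

Apply (10) to $S_af$ and $S_bg$ inside (9), and then use Step 2. This gives
$$\langle f,P_1^Dg\rangle\ge c\int\langle f,qw_z\rangle\,F_-(\Lambda(z))\,\langle g,qw_z\rangle\,dz .$$
Since $f,g\ge0$ are arbitrary, (2) follows. ∎

## 4. Proof of the upper bound (3)

### 4.1 Creating mass at the rate of the local eigenvalue

Let $\{z_i\}$ be a maximal $\frac18$-separated subset of $M$. Choose a Borel partition $\{Q_i\}$ of $M$ with $B(z_i,\frac1{16})\subset Q_i\subset B(z_i,\frac18)$. Put
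$$\mu_i=\mu(Q_i),\qquad \omega_{ij}=\sqrt{\mu_i\mu_j}\;w(z_i,z_j).$$
The Chapman–Kolmogorov equation, (A1) and (A3) give
$$\sum_k\omega_{ik}\omega_{kj}\le C\omega_{ij},\qquad \omega_{ij}\ge c\,(1+d(z_i,z_j))^{-\nu-\beta_2}.\tag{11}$$

Define $W=\lambda(z_i,\frac34)$ on $Q_i$. By domain monotonicity,
$$\Lambda(x)\le W(x)\le\lambda(x,\tfrac58)\qquad(x\in M).\tag{12}$$
Let $\theta=1$ if $\beta_2<2$, and $\theta=c_*/4$ otherwise. Fix $m<\infty$ and put $U=(\theta W)\wedge m$. No constant below depends on $m$. Define
$$I(s)=\int_0^sU(X_u)\,du,\qquad T_sf(x)=\mathbb E_x[e^{I(s)}f(X_s);\,s<\zeta].$$
Thus $T_s=e^{-s(H-U)}$ on $L^2(D)$.

**Proposition 9.** *$\|1_{Q_i}T_s1_{Q_j}\|_{L^2\to L^2}\le C\omega_{ij}$ for all $i,j$ and $0\le s\le1$.*

*Proof when $\beta_2<2$.* We combine three classical tools: IMS localization, Davies's exponential weights, and Meyer's separation of large jumps. The last of these is also used in [13].

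*Localization.* Let $\eta_j=1\wedge(2-8d(\cdot,z_j))^+$ and $\chi_j=\eta_j/(\sum_k\eta_k^2)^{1/2}$. Then $\sum_j\chi_j^2=1$, and $\chi_j$ vanishes off $B(z_j,\frac14)$. These balls have bounded overlap, so
$$\Gamma(x,y):=\sum_j(\chi_j(x)-\chi_j(y))^2\le C(1\wedge d(x,y)^2).$$
Expanding the squares and using (5),
$$\sum_j\mathfrak h(\chi_jf)=\mathfrak h(f)+\frac12\iint f(x)f(y)\Gamma(x,y)J(x,y)\,dx\,dy\le\mathfrak h(f)+C\|f\|_2^2 .$$
If $\chi_j(x)\ne0$, then $B(z_j,\frac38)\subset B(x,\frac58)$, so $U(x)\le\lambda(z_j,\frac38)$ by (12). Hence $\mathfrak h(\chi_jf)\ge\int U\chi_j^2f^2$. Summing over $j$ gives
$$H-U\ge-C.$$

*Small jumps.* Let $K_1$ be the operator on $L^2(D)$ with kernel $J(x,y)1_{\{d(x,y)>1\}}$. This kernel is at most $Cw$, so $\|K_1\|\le C$ and $\|1_{Q_i}K_1 1_{Q_j}\|\le C\omega_{ij}$. The operator $H_1=H-U+K_1$ satisfies $H_1\ge-C$. Its form is
$$\mathfrak h_1(f)=\frac12\iint_{d(x,y)\le1}(f(x)-f(y))^2J(x,y)\,dx\,dy+\int_D(\kappa+k_1-U)f^2,$$
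where $k_1(x)=\int_{d(x,y)>1}J(x,y)\,dy$. For a bounded 1-Lipschitz function $\psi$, (5) gives
$$\mathfrak h_1(e^\psi f,e^{-\psi}f)=\mathfrak h_1(f)-\iint_{d(x,y)\le1}\big(\cosh(\psi(x)-\psi(y))-1\big)f(x)f(y)J(x,y)\,dx\,dy\ge-C\|f\|_2^2 .$$
Differentiating $\|e^\psi e^{-sH_1}g\|_2^2$ in $s$, we deduce that $\|e^\psi e^{-sH_1}e^{-\psi}\|\le e^{Cs}$. Take $\psi=d(\cdot,z_j)\wedge d(z_i,z_j)$ and use (11). For $s\le1$ this gives
$$\|1_{Q_i}e^{-sH_1}1_{Q_j}\|\le Ce^{-d(z_i,z_j)}\le C\omega_{ij}.$$

*Large jumps.* Expand $T_s=e^{-s(H_1-K_1)}$ in its perturbation series. The $k$-th term is an integral, over a simplex of volume $s^k/k!$, of a product of $2k+1$ factors. Each factor is either $K_1$ or $e^{-uH_1}$ with $u\le1$. Insert $\sum_l1_{Q_l}$ between consecutive factors and use (11). The $(i,j)$ block of the $k$-th term then has norm at most $C^{2k+1}\omega_{ij}/k!$. Summing over $k$ completes the proof in this case.

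*Proof when $\beta_2\ge2$.* Let $\sigma=\inf\{s:d(X_s,X_0)\ge\frac14\}$ and $x\in D$. Under $\mathbb P_x$, (12) gives $U(X_s)\le\frac14c_*\lambda(x,\frac14)$ for $s<\sigma$. Lemma 8(a) therefore implies
$$\mathbb E_xe^{2I(\sigma\wedge\zeta)}\le3.$$
By (4), $\mathbb E_xe^{-2L\sigma}\le C/L$ for $L\ge1$.

We have $w_y\le Cw_y(x)$ on $B(x,2)$. Also, for $x'\in B(x,\frac14)$,
$$\int_{B(x,2)^c}J(x',z)w_y(z)\,dz\le Cp(2,x',y)\le Cw_y(x).$$
Split according to whether $X_\sigma\in B(x,2)$, and use (6) and Cauchy–Schwarz:
$$\begin{aligned}\mathbb E_x[e^{I(\sigma)-L\sigma}w_y(X_\sigma);\sigma<\zeta]&\le Cw_y(x)\Big(\mathbb E_x[e^{I(\sigma)-L\sigma};\sigma<\zeta]+\mathbb E_x\int_0^{\sigma\wedge\zeta}e^{I(s)-Ls}ds\Big)\\&\le CL^{-1/2}w_y(x).\end{aligned}$$
Fix $L$ so that the right side is at most $\frac12w_y(x)$. Note also that $\mathbb E_x[e^{I(s)}w_y(X_s);s<\sigma\wedge\zeta]\le Cw_y(x)$ for all $s$.

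Let $0=\sigma_0,\sigma_1,\dots$ be the successive iterates of $\sigma$. They tend to infinity because the paths are càdlàg. Decompose according to $\sigma_k\le s<\sigma_{k+1}$ and apply the strong Markov property. For $s\le1$,
$$T_sw_y(x)\le Ce^L\sum_{k\ge0}\mathbb E_x[e^{I(\sigma_k)-L\sigma_k}w_y(X_{\sigma_k});\sigma_k<\zeta]\le Ce^L\sum_{k\ge0}2^{-k}w_y(x).$$
Since $1_{Q_j}\le C\mu_jw_{z_j}$, it follows that $T_s1_{Q_j}\le C\mu_jw(z_i,z_j)$ on $Q_i$. The same holds with $i$ and $j$ exchanged. As $T_s$ is symmetric, Schur's test gives the proposition. ∎

We apply this to $h_{s,x}=p_D(s,x,\cdot)$ with $s\le1$. By Lemma 7 and (7), $h_{s,x}\le Cs^{-1}q(x)p(s,x,\cdot)$. Moreover,
$$\sup_{Q_j}p(s,x,\cdot)\le Cs^{-\gamma}w(x,z_j),\qquad \int_{Q_j}p(s,x,z)\,dz\le C\mu_jP_sw_{z_j}(x)\le C\mu_jw(x,z_j).$$
Hence $\|1_{Q_j}h_{s,x}\|_2\le Cs^{-1-\gamma/2}q(x)\sqrt{\mu_j}\,w(x,z_j)$. Sum over $j$, using Proposition 9 and the Chapman–Kolmogorov equation, to get
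$$\|1_{Q_i}T_uh_{s,x}\|_2\le Cs^{-1-\gamma/2}\,q(x)\sqrt{\mu_i}\;w(x,z_i)\qquad(0\le u\le1).\tag{13}$$

### 4.2 Jensen's inequality on an adapted time window

For $k\ge2$ put
$$s_k=2^{-k},\qquad t_k=1-2s_k\ge\tfrac12,\qquad b_k=2^{k-1}-2,\qquad I_k=\int_{s_k}^{1-s_k}U(X_u)\,du .$$
Define a positive, decreasing, convex function on $[0,\infty)$ by
$$G_k(a)=\begin{cases}e^{-a},&a\ge b_k,\\ e^{-b_k}(1+b_k-a),&a<b_k.\end{cases}$$

Fix a path. The sequence $I_k$ is nondecreasing and bounded, so there is a first $k\ge2$ with $I_k\le2^k$. For this $k$ we have $I_k\ge b_k$: this is trivial if $k=2$, and otherwise $I_k\ge I_{k-1}>2^{k-1}$. Also
$$0\le I_k/t_k-I_k=2s_kI_k/t_k\le4.$$
Hence $e^{I_k}G_k(I_k/t_k)\ge e^{-4}$ for this $k$. By Jensen's inequality, every path therefore satisfies
$$1\le2e^4\sum_{k\ge2}e^{I_k}\int_{s_k}^{1-s_k}G_k(U(X_u))\,du.\tag{14}$$

Multiply (14) by $f(X_0)g(X_1)1_{\{\zeta>1\}}$, with $f,g\ge0$, and integrate with respect to $\int\mathbb P_x(\cdot)\,dx$. By the Markov property and symmetry, for almost all $x,y\in D$,
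$$p_D(1,x,y)\le2e^4\sum_{k\ge2}\int_0^{t_k}\big\langle T_uh_{s_k,x},\ G_k(U)\,T_{t_k-u}h_{s_k,y}\big\rangle\,du .$$
The function $U$ is constant on each $Q_i$. Apply Cauchy–Schwarz on each $Q_i$, and then (13). With $N=\gamma+2$ and $G=\sum_{k\ge2}2^{kN}G_k$, we obtain
$$\begin{aligned}p_D(1,x,y)&\le Cq(x)q(y)\sum_i\mu_i\,w(x,z_i)\,G(U(z_i))\,w(z_i,y)\\&\le Cq(x)q(y)\int w(x,z)\,G(U(z))\,w(z,y)\,dz.\end{aligned}\tag{15}$$

We claim that $G(a)\le C(1+a)^Ne^{-a}$. The terms with $b_k\le a$ form a geometric sum with this bound. If $\delta_k=b_k-a>0$, then $2^k=2(a+\delta_k+2)\le4(1+a)(1+\delta_k)$. So the $k$-th term is at most
$$4^N(1+a)^Ne^{-a}\,(1+\delta_k)^{N+1}e^{-\delta_k}.$$
The numbers $\delta_k$ are at least 2 apart, so these terms also sum to at most $C(1+a)^Ne^{-a}$. This proves the claim.

Finally, $G$ is decreasing, so (12) gives $G(U)\le G(\theta\Lambda)+G(m)$. Letting $m\to\infty$ in (15) proves (3). ∎

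## 5. Proof of Theorem 1, and optimality in Theorem 2

**Proof of Theorem 1.** By Lemma 8(b), on $D$ we have
$$F_-(\Lambda)\ge e^{-(1+\gamma)\Lambda}\ge e^{-C/q}.$$
So (2) gives the lower bound.

For the upper bound put $c_1=\theta/(4e)$. If $\Lambda(z)<\infty$, then Lemma 8(c) gives
$$\frac1{V(z,1)}\int_{D\cap B(z,1)}e^{-c_1/q(z')}dz'\ge c(1+\Lambda(z))^{-\gamma}e^{-\theta\Lambda(z)/2}\ge c'(1+\Lambda(z))^{\gamma+2}e^{-\theta\Lambda(z)} .$$
Insert this in (3). Replace $w(x,z)w(z,y)$ by the comparable quantity $w(x,z')w(z',y)$, and integrate out $z$. ∎

**Optimality of the powers.** Consider $\Delta^{\alpha/2}$ on $\mathbb R^n$, with $\phi(r)=r^\alpha$, $\kappa=0$ and $t=1$. Let $\varepsilon$ be small and let $\ell$ be the principal eigenvalue of $B(0,\varepsilon)$. By scaling, $\ell=c\varepsilon^{-\alpha}$, so $\varepsilon^n\asymp\ell^{-\gamma}$.

Suppose (3) holds for all $D$ with $\theta=1$ and a power $b$ in place of $\gamma+2$. Take $D=B(0,\varepsilon)$. The eigenfunction expansion and scaling give $p_D(1,0,0)\ge c\varepsilon^{-n}e^{-\ell}$. Also $q(0)\le C/\ell$, and $\Lambda\ge\ell$ everywhere. Hence $\ell^\gamma\le C\ell^{b-2}$ for all large $\ell$, which forces $b\ge\gamma+2$.

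Suppose (2) holds for all $D$ with a power $b$ in place of $-\gamma$. Take $|x|=3$, $y=-x$, $0<\eta<\varepsilon$, and
$$D=B(0,\varepsilon)\cup B(x,\eta)\cup B(y,\eta).$$
Then $\Lambda=\ell$ on $B(0,\frac12)$, so $p_D(1,x,y)\ge c\,q(x)q(y)\,\ell^be^{-\ell}$.

The jumps between the three balls form an operator of uniformly bounded norm, so $H\ge\ell-C$. Take $s=1/\ell$ and write $p_D(1,x,y)=\langle h_{s,x},P^D_{1-2s}h_{s,y}\rangle$. By Lemma 7 and (7),
$$p_D(1,x,y)\le Ce^{-\ell}q(x)q(y)\,\|s^{-1}p(s,x,\cdot)\|_{L^2(D)}\,\|s^{-1}p(s,y,\cdot)\|_{L^2(D)} .$$
As $\eta\to0$, each norm tends to the corresponding norm over $B(0,\varepsilon)$, which is at most $C\varepsilon^{n/2}$. Hence $\ell^b\le C\ell^{-\gamma}$ for all large $\ell$, which forces $b\le-\gamma$. This completes the proof of Theorem 2. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 3.** Assume statement 3, fix $t<t_0$, and normalize to $t=1$. Constants may now depend on $A$. For $x\in D$ and $z\in B(x,\frac12)$ we have $\Lambda(z)\le\lambda(x,\frac12)\le C$. Restricting the integral in (2) to this ball gives
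$$p_D(1,x,y)\ge c\,q(x)q(y)w(x,y).$$
The reverse inequality, with another constant, holds by (3). Integrate the lower bound in $y$ over the set $Z\subset B(x,1)$ from Lemma 8(c). This gives $\mathbb P_x(\zeta>1)\ge cq(x)$. With (7), we get $q(x)\asymp\mathbb P_x(\zeta>1)$, and statement 1 follows.

Statement 1 trivially implies statement 2. Assume statement 2 with constant $A$. Integrate it in $y$ and divide by $\mathbb P_x(\zeta>t)$, which is positive by Theorem 1. We get
$$1\le A\int p(t,x,y)\,\mathbb P_y(\zeta>t)\,dy .$$
By (4), there is $L=L(A)$ such that $\mathbb P_x(X_t\notin B(x,Lr_t))\le1/(2A)$. So some $y\in B(x,Lr_t)$ has $\mathbb P_y(\zeta>t)\ge1/(2A)$, and hence $q_t(y)\ge1/(4A)$. By Lemma 8(b),
$$\lambda(x,(L+1)r_t)\le\lambda(y,r_t)\le CA/t .$$
Given $r$ with $\phi(r)<t_0$, take $t=\phi(r/(L+1))$. This gives statement 3. ∎

In the next two proofs we use that (A1)–(A3) remain valid, with other constants, when $\phi$ is multiplied by a positive constant. This lets us adjust the radius in the definition of $\Lambda_t$.

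**Proof of Corollary 4.** Put $s=(1-\varepsilon)t$. Apply (2) at time $s$ with the scale function $(1-\varepsilon)\phi$. The radius is then $r_t$, so the eigenvalue term is $(1-\varepsilon)\Lambda_t$. Compare with (3) at time $t$, using $q_t\le q_s$, the bounds $p(t,x,z)\le C_\varepsilon p(s,x',z)$ and $p(t,z,y)\le C_\varepsilon p(s,z,y)$, and
$$(1+a)^{\gamma+2}e^{-a}\le C_\varepsilon F_-((1-\varepsilon)a).$$
This gives the stated inequality. ∎

**Proof of Corollary 5.** Fix $t>0$, and let constants depend also on $t,\phi,D,\kappa$. We have $p(t,x,y)\asymp j(x-y)$ and $q_t\asymp q_1$. Also
$$j*j\le Cj,\qquad j(x-z)j(z)\le Cj(x).$$
Apply (3) with the scale function $t\phi/\phi(1)$, for which the radius is 1:
$$p_D(t,x,y)\le Cq_1(x)q_1(y)\int j(x-z)F(z)j(z-y)\,dz,\qquad F(z)=(1+t\lambda(z,1))^{\gamma+2}e^{-t\lambda(z,1)}.\tag{16}$$
We have $\lambda(z,1)\to\infty$ as $|z|\to\infty$. Otherwise there would be an infinite orthonormal sequence with bounded energy, contradicting compactness of the resolvent. So $F$ vanishes at infinity.

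*Ground state.* The function $\varphi_1$ is a constant multiple of $P_t^D\varphi_1$, so it is bounded. Restricting the integral in (2) to a fixed ball in $D$ gives $\varphi_1\ge cq_1j$.

By (16), $\varphi_1\le Cq_1v$, where $v=j*(F\cdot(j*\varphi_1))$ is bounded. In particular $\varphi_1\le Cv$. Split $F$ into a compactly supported part and a uniformly small part. For every $\delta>0$ this gives
$$v\le C_\delta\,j+\delta\,j*v.$$
For small $\delta$, iteration yields $v\le Cj$. Thus $\varphi_1\asymp q_1j$.

*Sufficiency.* If $t>t_*$, then $F\le Cj^2$. The integral in (16) is then at most $Cj(x)(j*j)(y)\le Cj(x)j(y)$. Hence $p_D(t,x,y)\le C\varphi_1(x)\varphi_1(y)$.

*Necessity.* Suppose this last bound holds at time $t$. If $\lambda(z,1)<\infty$, choose $x\in D\cap B(z,1)$. Apply (2) with the scale function $t\phi/\phi(2)$, for which the radius is 2. Since $\lambda(z',2)\le\lambda(z,1)$ for $z'\in B(z,1)$,
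$$c\,q_1(x)^2F_-(t\lambda(z,1))\le p_D(t,x,x)\le Cq_1(x)^2j(z)^2 .$$
Thus
$$2\log(1/j(z))\le t\lambda(z,1)+\gamma\log(1+t\lambda(z,1))+C.$$
Divide by $\lambda(z,1)$ and let $|z|\to\infty$ to get $t_*\le t$.

Intrinsic ultracontractivity means that the bound holds for every $t>0$, which is now equivalent to $t_*=0$. The last assertion follows because $\log(1/j(z))\asymp\log|z|$ for large $|z|$. ∎
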